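# Approximation of complete Kähler–Einstein metrics on Stein manifolds by compact ones

Claude

*Autonomous unpublished manuscript*

**A.M.S. Classification:** 32Q20, 32E30, 53C25, 32F45

**Table of contents**

1. Introduction
2. Analytic polyhedra in submanifolds of products of curves
3. Convergence of the Kähler–Einstein and Kobayashi metrics
4. Jets of Kähler–Einstein metrics on compact manifolds

References

## 1. Introduction

A compact complex manifold with ample canonical bundle has a unique Kähler–Einstein metric ([Au78], [Ya78a]), but the existence proof says little about how this metric can look around a given point. We consider two forms of this problem. Which complete Kähler–Einstein manifolds are limits of compact ones? And does compactness force the metric to satisfy local equations other than the consequences of the Einstein equation?

Our main result (Theorem 1.1) answers the first question for Stein manifolds: all of them are limits. The non-Stein case is left open. A version of the construction with parameters shows that the answer to the second question is negative (Theorem 1.4 and Corollary 1.5).

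Manifolds are connected unless we say otherwise. By a *Kähler–Einstein metric* we always mean a Kähler form $\omega=i\sum g_{a\bar b}\,dz_a\wedge d\bar z_b$ with $\mathrm{Ric}(\omega)=-\omega$. In a holomorphic chart, the *potential* $\varphi=\log\det(g_{a\bar b})$ then satisfies
$$\omega=i\partial\bar\partial\varphi,\qquad \det(\varphi_{a\bar b})=e^{\varphi}.\tag{1.1}$$
If $X$ is compact and $K_X$ is ample, we denote its Kähler–Einstein metric by $\omega_X$. We say that domains $\Pi_j\subset M$ *exhaust* $M$ if each compact subset of $M$ lies in $\Pi_j$ for all large $j$.

**Theorem 1.1.** *Let $M$ be an $n$-dimensional Stein manifold with a complete Kähler–Einstein metric $\omega$. Then there exist $n$-dimensional projective manifolds $X_j$ with ample canonical bundle, domains $\Pi_j\Subset M$ exhausting $M$, and holomorphic open embeddings $\iota_j:\Pi_j\to X_j$, such that*
$$\iota_j^*\omega_{X_j}\longrightarrow\omega\quad\text{in the $C^\infty$ topology on compact subsets of $M$.}$$
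*Moreover, each $X_j$ can be taken to be a submanifold of a product of compact curves of genus at least $2$.*

Thus $(M,\omega)$ is a pointed Cheeger–Gromov limit of compact Kähler–Einstein manifolds. No assumption is made on the curvature, the topology or the behaviour at infinity of $M$.

Theorem 1.1 is a complex counterpart of a theorem of Brooks [Br86], by which a convex cocompact Kleinian group lies in a cocompact one after an arbitrarily small deformation. In higher real dimension, particular Einstein manifolds occur as limits in the gluing constructions of Anderson [An06], Bamler [Ba12] and Fine–Premoselli [FP20]. In the Kähler case, limits of sequences of bounded volume were described by Song–Sturm–Wang [SSW20]; they are quasi-projective. When the volume is unbounded, towers of finite coverings give certain covering spaces of compact manifolds.

The closest earlier result that we know is due to Guenancia and Hamenstädt [GH25]. They describe the Kähler–Einstein metrics of certain branched covers of ball quotients, which near the branch divisor are asymptotic to the metric of a Thullen domain $\{|z_1|^{2d}+|z'|^2<1\}$. Our proof needs no model metric and no gluing.

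The argument is as follows. By an algebraic approximation theorem of Stout ([St84], [DLS94]), a large piece of $M$ is an analytic polyhedron $\Pi$, defined in a projective manifold $Z$ by inequalities $|P_i|<1$ with $P_i$ rational. We pull back by each $P_i$ the double cover of $\mathbb P^1$ branched at the $2m$-th roots of unity. This gives a manifold $X$ which still contains $\Pi$. As $m$ grows, the branch divisors accumulate on the faces of $\Pi$, and the Schwarz lemma shows that these faces recede to infinite distance in $X$. A localized maximum principle then compares the volume forms of $\omega_X$ and $\omega$ in both directions.

**Corollary 1.2.** *The following manifolds, with their complete Kähler–Einstein metrics, are pointed limits of compact Kähler–Einstein manifolds:*

(i) *bounded pseudoconvex domains in $\mathbb C^n$, in particular Teichmüller spaces and bounded homogeneous domains;*

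(ii) *Stein covering spaces of compact manifolds with ample canonical bundle;*

(iii) *affine manifolds $Z\setminus H$, where $Z$ is a projective manifold, $H$ is a simple normal crossing divisor and $K_Z+H$ is ample.*

*Proof (assuming Theorem 1.1).* All these manifolds are Stein. The complete metric is given by [CY80] and [MY83] in case (i), by pull-back in case (ii), and by [Ko84] in case (iii). ∎

A nonsymmetric bounded homogeneous domain covers no compact complex manifold [Ha57], so case (i) cannot be reached by towers of coverings. In case (ii), no residual finiteness is required.

The construction also approximates the Kobayashi–Royden pseudometric $\kappa$ and the Kobayashi pseudodistance $d$. We normalize them so that $\kappa_\Delta=2|ds|/(1-|s|^2)$ on the unit disc $\Delta$. On a hyperbolic Riemann surface they then agree with the Kähler–Einstein length element and distance.

**Theorem 1.3.** *Let $M$ be any Stein manifold. There exist compact submanifolds $X_j$ of products of curves of genus at least $2$, domains $\Pi_j\Subset M$ exhausting $M$, and holomorphic open embeddings $\iota_j:\Pi_j\to X_j$, such that $\iota_j^*\kappa_{X_j}\to\kappa_M$ and $\iota_j^*d_{X_j}\to d_M$ pointwise. If $M$ has a complete Kähler–Einstein metric, the same sequence can be used in Theorem 1.1.*

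We now turn to the local question. For $k\ge2$, let $\mathcal E_k$ be the set of real polynomials $\varphi(z,\bar z)$ on $\mathbb C^n$, of degree at most $k$, such that
$$(\varphi_{a\bar b}(0))>0,\qquad \log\det(\varphi_{a\bar b})-\varphi=O(|z|^{k-1}).$$
It contains the $k$-jet at $0$ of every local solution of (1.1), and it is a connected real analytic manifold (Lemma 4.1). Let $\mathcal E_k^{\rm c}\subset\mathcal E_k$ be the set of $k$-jets of potentials of compact Kähler–Einstein manifolds, taken at arbitrary points and in arbitrary holomorphic charts.

**Theorem 1.4.** *For all $n\ge1$ and $k\ge2$, the set $\mathcal E_k^{\rm c}$ has nonempty interior in $\mathcal E_k$. The jet of the unit ball lies in the closure of this interior.*

The jets in this open set are realized exactly. To pass from approximation to exact realization, we use Schumacher's theorem [Sc12] that Kähler–Einstein potentials depend plurisubharmonically on holomorphic parameters.

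**Corollary 1.5.** *Suppose that a polynomial identity in the components of the metric, the curvature tensor and its covariant derivatives holds on all compact Kähler–Einstein manifolds of dimension $n$, in all holomorphic charts. Then it holds for every germ of Kähler–Einstein metric in dimension $n$.*

*Proof (assuming Theorem 1.4).* For $k$ large, the identity expresses the vanishing of a real analytic function on the connected manifold $\mathcal E_k$. By hypothesis, this function vanishes on a nonempty open set. ∎

## 2. Analytic polyhedra in submanifolds of products of curves

For $m\ge3$, let $C_m$ be the smooth projective curve with affine equation $w^2=1-s^{2m}$. It has genus $m-1$, and we give it the metric of curvature $-1$. Let $\pi:C_m\to\mathbb P^1$ be the double cover defined by $s$. Over the unit disc it has the section
$$\sigma:\Delta\to C_m,\qquad \sigma(s)=\big(s,\sqrt{1-s^{2m}}\,\big).$$

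**Lemma 2.1.** *The set $\sigma(\Delta)$ contains the open ball with centre $\sigma(0)$ and radius $\rho_m$, where*
$$\cosh\rho_m=\frac{1}{\sqrt2\,\sin(\pi/2m)}.$$
*In particular, $\rho_m\to\infty$.*

*Proof.* The reflection in the unit circle has two lifts $(s,w)\mapsto(1/\bar s,\pm i\bar w/\bar s^{\,m})$, and both are isometries of $C_m$. Each arc of $\pi^{-1}(\partial\Delta)$ between consecutive branch points is fixed pointwise by one of them, so it is geodesic. At a branch point, $\pi$ doubles angles. Hence the closure of $\sigma(\Delta)$ is a hyperbolic polygon with $2m$ sides and right angles.

The isometry $(s,w)\mapsto(e^{i\pi/m}s,w)$ shows that this polygon is regular, with centre $\sigma(0)$. Its inradius is the side opposite to the angle $\pi/4$ in a triangle with angles $\pi/2$, $\pi/4$, $\pi/2m$. This gives the formula. ∎

Write $s=\pi_1/\pi_0$, where $\pi_0,\pi_1$ are sections of $\pi^*\mathcal O(1)$ without common zero. Let $Z$ be a projective manifold of dimension $n$, let $L$ be a very ample line bundle on $Z$, and fix an integer $N>2n$. To each parameter
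$$\lambda=(a_i,b_i)_{1\le i\le N}\in\Lambda:=H^0(Z,L)^{2N}$$
we associate the subscheme
$$X_\lambda=\big\{(z,c_1,\dots,c_N)\in Z\times C_m^N:\ a_i(z)\,\pi_0(c_i)=b_i(z)\,\pi_1(c_i)\ \text{ for all } i\big\}.\tag{2.1}$$

**Lemma 2.2.** *There is a dense Zariski open set $G_m\subset\Lambda$ with the following properties:*

(i) *over $G_m$, the $X_\lambda$ form a smooth proper family of possibly disconnected $n$-dimensional manifolds;*

(ii) *for $\lambda\in G_m$, the canonical bundle of $X_\lambda$ is ample;*

(iii) *for $\lambda\in G_m$, the projection $X_\lambda\to C_m^N$ is an embedding.*

*Proof.* At a fixed point $(z,c)$, the equations (2.1) are $N$ independent linear conditions on $\lambda$. The total space of the family is therefore a vector bundle over $Z\times C_m^N$, and it is smooth of dimension $\dim\Lambda+n$. Every $X_\lambda$ is nonempty, since it maps onto $Z$. Generic smoothness gives (i).

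By adjunction, $K_{X_\lambda}$ is the restriction of the external tensor product of $K_Z\otimes L^N$ with $N$ copies of $K_{C_m}\otimes\pi^*\mathcal O(1)$. The bundle $K_Z\otimes L^{n+1}$ is globally generated, by Kodaira vanishing and Castelnuovo–Mumford regularity. As $N\ge n+2$, we obtain (ii).

Let $\xi\subset Z$ be a subscheme of length $2$. If $\xi$ lies in a fibre of $X_\lambda\to C_m^N$, then $a_i|_\xi$ and $b_i|_\xi$ are linearly dependent for each $i$. Since $H^0(Z,L)\to H^0(\xi,L)$ is onto, this condition has codimension $N$ in $\Lambda$. The subschemes $\xi$ form a variety of dimension $2n<N$. So, after shrinking $G_m$, every nonempty fibre is a reduced point, which proves (iii). ∎

Now let $\lambda\in G_m$, and let $V\subset Z$ be an open set on which no $b_i$ vanishes. Put $P_i=a_i/b_i$. Suppose that $\Pi$ is a connected component of
$$\{z\in V:\ |P_i(z)|<1\text{ for all }i\}$$
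and that $\Pi\Subset V$. The map
$$\iota(z)=\big(z,\sigma(P_1(z)),\dots,\sigma(P_N(z))\big)\tag{2.2}$$
is a holomorphic open embedding of $\Pi$ into $X_\lambda$. Let $X$ be the component of $X_\lambda$ containing its image.

**Lemma 2.3.** *Let $z\in\Pi$ satisfy $|P_i(z)|\le r<1$ for all $i$, and suppose that*
$$R<\rho_m-\log\frac{1+r}{1-r}.\tag{2.3}$$
*Then the closed ball of $X$ with centre $\iota(z)$ and radius $R$ lies in $\iota(\Pi)$. This holds both for the distance defined by $\omega_X$ and for the Kobayashi distance.*

*Proof.* We first check that $\iota(\Pi)$ is a connected component of $X^\circ=X\cap(Z\times\sigma(\Delta)^N)$. It is open and connected. If $\iota(z_\nu)$ tends to $(y,c)\in X^\circ$, then $y\in\overline\Pi\subset V$ and $P_i(y)=\pi(c_i)\in\Delta$. Hence $y\in\Pi$ and $(y,c)=\iota(y)$. So $\iota(\Pi)$ is also closed in $X^\circ$.

By the Schwarz lemma [Ya78b], every holomorphic map $f:X\to C_m$ satisfies $f^*\omega_{C_m}\le\omega_X$. Thus the projections $c_i:X\to C_m$ do not increase lengths. Also, $\sigma(P_i(z))$ is at distance at most $\log\frac{1+r}{1-r}$ from $\sigma(0)$.

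Consider a path which starts at $\iota(z)$ and is shorter than the right side of (2.3). By Lemma 2.1, each of its projections stays in $\sigma(\Delta)$. The path therefore stays in $X^\circ$, hence in $\iota(\Pi)$.

For the Kobayashi distance, apply the same argument to the path formed by the images of the geodesic segments in a chain of holomorphic discs. ∎

We shall use Stout's theorem [St84] in the form proved in [DLS94, Theorem 1.6]: *a relatively compact Runge domain $W$ in a Stein manifold is biholomorphic to a Runge domain in some affine algebraic manifold $Y$.* In particular, the regular functions on $Y$ are dense in $\mathcal O(W)$.

**Proposition 2.4.** *Let $M$ be a Stein manifold, $K\subset M$ a compact set and $R>0$. Then there exist a domain $\Pi$ with $K\subset\Pi\Subset M$, a compact submanifold $X$ of some $C_m^N$ with $K_X$ ample, and a holomorphic open embedding $\iota:\Pi\to X$, such that $\iota(\Pi)$ contains every closed ball of radius $R$ centred in $\iota(K)$. This holds for both distances of Lemma 2.3.*

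*Proof.* We may assume that $K$ is connected. Choose an open set $V\Subset M$ containing the holomorphic hull of $K$, and a Runge domain $W\Subset M$ containing $\overline V$. Identify $W$ with a Runge domain in an affine manifold $Y$.

For each $y\in\partial V$ there is $f\in\mathcal O(M)$ with $|f(y)|>1>\max_K|f|$. By compactness and approximation, we find regular functions $p_1,\dots,p_N$ on $Y$ and $r<1$ such that
$$\max_i|p_i|<r\ \text{ on }K,\qquad \max_i|p_i|>1\ \text{ on }\partial V.\tag{2.4}$$
Adding zero functions, we may assume $N>2n$. Fix $m$ so large that (2.3) holds.

Resolve the singularities of a projective closure of $Y$ by blow-ups with centres at infinity [Hi64]. We obtain a projective manifold $Z\supset Y$ such that $Z\setminus Y$ is the support of an effective ample divisor $H$. (Take a large multiple of the pull-back of the hyperplane at infinity, minus a suitable exceptional divisor.) For $q$ large, $L=\mathcal O(qH)$ is very ample and $p_i=a_i/b_i$, where $a_i\in H^0(Z,L)$ and every $b_i$ is the canonical section of $L$.

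Perturb $\lambda=(a_i,b_i)$ slightly so that it lies in $G_m$. The new $b_i$ still have no zeros on $\overline V$, and the new quotients $P_i$ still satisfy (2.4). The component $\Pi$ of $\{z\in V:\max_i|P_i(z)|<1\}$ containing $K$ is then relatively compact in $V$. Lemmas 2.2 and 2.3 give the result. ∎

## 3. Convergence of the Kähler–Einstein and Kobayashi metrics

Our first lemma is a local form of the Schwarz lemma for volumes ([Ya78b], [MY83]); the cut-off argument goes back to Cheng and Yau. We write $\Delta_\omega=\sum g^{a\bar b}\partial_a\partial_{\bar b}$.

**Lemma 3.1.** *There is a constant $A=A(n)$ with the following property. Let $\omega$ be a Kähler–Einstein metric on an $n$-dimensional manifold $U$, and suppose that the ball $B(x,R)$, with $R\ge1$, is relatively compact in $U$. If $w\in C^2(U)$ satisfies*
$$\omega+i\partial\bar\partial w\ge0,\qquad(\omega+i\partial\bar\partial w)^n\ge e^w\omega^n,$$
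*then $w(x)\le n\log(1+A/R)$.*

*Proof.* Put $v=e^{w/n}$. The inequality between arithmetic and geometric means gives $\Delta_\omega\log v\ge v-1$. Let $\rho$ be the distance from $x$. The function $\log v+2\log(R^2-\rho^2)$ attains its maximum at some $y\in B(x,R)$.

Suppose first that $\rho^2$ is smooth near $y$. The Laplacian comparison theorem gives $\Delta_\omega\rho^2\le A_1(1+\rho)$ with $A_1=A_1(n)$, and we have $|\partial\rho^2|^2=2\rho^2$. Hence, at $y$,
$$v-1\le-2\Delta_\omega\log(R^2-\rho^2)\le\frac{2A_1(1+R)}{R^2-\rho^2}+\frac{4R^2}{(R^2-\rho^2)^2}.$$
Therefore
$$R^4v(x)\le(R^2-\rho(y)^2)^2\,v(y)\le R^4+AR^3.$$

If $y$ lies in the cut locus of $x$, we use Calabi's barrier argument. Replace $\rho$ by $\tau+\mathrm{dist}(x_\tau,\cdot)$, where $x_\tau$ lies at distance $\tau$ from $x$ on a minimizing geodesic to $y$. This function is smooth near $y$, is at least $\rho$, and equals $\rho$ at $y$. The same computation applies, and we let $\tau\to0$. ∎

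**Lemma 3.2.** *Let $\omega$ and $\omega_j$ be Kähler–Einstein metrics on $U$, not necessarily complete. If $\omega_j^n/\omega^n\to1$ locally uniformly, then $\omega_j\to\omega$ in the $C^\infty$ topology on compact sets.*

*Proof.* We use Savin's theorem on small solutions [Sa07, Theorem 1.1], in the following form. Let $F(D^2w,w,x)$ be continuous and degenerate elliptic, with $F(0,0,x)=0$. Suppose that $F$ is uniformly elliptic and has bounded $C^2$ norm where $\|D^2w\|$ and $|w|$ are at most $\delta$. Then every viscosity solution of $F=0$ on the unit ball, of sufficiently small supremum norm, has $C^{2,\alpha}$ norm at most $\delta$ on the ball of radius $1/2$.

The functions $w_j=\log(\omega_j^n/\omega^n)$ tend to $0$ locally uniformly, and $\omega_j=\omega+i\partial\bar\partial w_j$ by (1.1). In a relatively compact chart they solve
$$F:=\frac{\det^+(g_{a\bar b}+w_{a\bar b})}{\det(g_{a\bar b})}-e^w=0,$$
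where $\det^+$ is the determinant on nonnegative Hermitian matrices and is $0$ on the others. This $F$ satisfies the hypotheses for $\delta$ small.

So for large $j$ the $w_j$ are locally bounded in $C^{2,\alpha}$, and their equations are uniformly elliptic. Schauder estimates bound all higher derivatives, and hence $w_j\to0$ in $C^\infty$ on compact sets. ∎

*Proof of Theorem 1.1.* Fix $x_0\in M$. Since $\omega$ is complete, the closed ball $K_j$ with centre $x_0$ and radius $2j$ is compact. Apply Proposition 2.4 with $K=K_j$ and $R=j$. We obtain $\iota_j:\Pi_j\to X_j$, and we put $\omega_j=\iota_j^*\omega_{X_j}$.

Let $x\in B(x_0,j)$. The $\omega$-ball with centre $x$ and radius $j$ lies in $K_j$, so it is relatively compact in $\Pi_j$. By Proposition 2.4, the $\omega_j$-ball with the same centre and radius is also relatively compact in $\Pi_j$.

Apply Lemma 3.1 first to $\omega$ and $w=\log(\omega_j^n/\omega^n)$, and then to $\omega_j$ and $-w$. We get
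$$\Big|\log\frac{\omega_j^n}{\omega^n}\Big|\le n\log\Big(1+\frac Aj\Big)\quad\text{on }B(x_0,j).$$
Lemma 3.2 completes the proof. ∎

*Proof of Theorem 1.3.* Apply Proposition 2.4 with $R=j$ to any exhausting sequence of compact sets $K_j$. If $M$ has a complete Kähler–Einstein metric, use the sequence above.

A holomorphic disc in $M$, restricted to a slightly smaller disc, lies in $\Pi_j$ for large $j$. The same is true of a finite chain of discs. Hence
$$\limsup\iota_j^*\kappa_{X_j}\le\kappa_M,\qquad\limsup\iota_j^*d_{X_j}\le d_M.$$

Conversely, let $f:\Delta\to X_j$ be holomorphic with $f(0)\in\iota_j(K_j)$. It maps the disc $|s|<\tanh(j/2)$ into $\iota_j(\Pi_j)$. Therefore $\iota_j^*\kappa_{X_j}\ge\tanh(j/2)\,\kappa_M$ over $K_j$.

Finally, fix $x,y\in M$ and put $\ell=d_M(x,y)+1$. For large $j$, the distance from $\iota_j(x)$ to $\iota_j(y)$ is computed by chains of length less than $\ell$. Write each link of such a chain as a disc $f$ going from $f(0)$ to $f(a)$, where $|a|<\tanh(\ell/2)$. The point $f(0)$ is within distance $\ell$ of $\iota_j(x)$. So $f$ maps the disc of radius $\tau_j=\tanh((j-\ell)/2)$ into $\iota_j(\Pi_j)$.

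The maps $s\mapsto\iota_j^{-1}f(\tau_js)$ form a chain in $M$ from $x$ to $y$. Since $\tau_j\to1$, its length is at most $1+o(1)$ times the original length, uniformly in the chain. Thus $d_M(x,y)\le\liminf d_{X_j}(\iota_j(x),\iota_j(y))$. ∎

## 4. Jets of Kähler–Einstein metrics on compact manifolds

In this section we prove Theorem 1.4. We deform the unit ball so that the first variations of its potential span all directions in $\mathcal E_k$, and we approximate the deformation by a holomorphic family of compact manifolds. Let $D$ be the dimension of the space of real harmonic polynomials of degree at most $k$ on $\mathbb C^n$.

**Lemma 4.1.** *The set $\mathcal E_k$ is a connected real analytic manifold of dimension $D$.*

*Proof.* For $k=2$ there is the single equation $\varphi(0)=\log\det(\varphi_{a\bar b}(0))$, and the assertion is clear.

Let $k\ge3$. The homogeneous part of $\varphi$ of degree $k$ enters the equations only in degree $k-2$. It does so through the constant coefficient Laplacian associated with $(\varphi_{a\bar b}(0))$. This operator maps the homogeneous polynomials of degree $k$ onto those of degree $k-2$. Hence $\mathcal E_k\to\mathcal E_{k-1}$ is an analytic affine bundle, whose rank is the dimension of the space of homogeneous harmonic polynomials of degree $k$. ∎

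We recall Fefferman's form of equation (1.1) [Fe76]. For a positive $C^2$ function $u$, put
$$\psi[u]=-(n+1)\log u+n\log(n+1),\qquad J(u)=(-1)^n\det\begin{pmatrix}u&u_{\bar b}\\u_a&u_{a\bar b}\end{pmatrix}.$$
Then
$$\det(\psi[u]_{a\bar b})=J(u)\,e^{\psi[u]}.\tag{4.1}$$
For $u^0=1-|z|^2$ we have $J(u^0)=1$, and $\varphi^0=\psi[u^0]$ is the potential of the ball. Put $E=\sum z_a\partial_a$. The Laplacian of the ball is
$$\Delta_0=\frac{u^0}{n+1}\Big(\sum\partial_a\partial_{\bar a}-E\bar E\Big).$$
Differentiating (4.1), we find
$$\frac{d}{dt}\Big|_{t=0}J(u^0-tH)=(n+1)(\Delta_0-1)\frac H{u^0}=\sum_aH_{a\bar a}-(E-1)(\bar E-1)H=:\mathcal LH.\tag{4.2}$$
The first and last expressions are polynomials in $z$ and the $2$-jet of $H$, so they agree outside the ball as well.

**Lemma 4.2.** *There are real functions $H_1,\dots,H_D\in C^2_c(\mathbb C^n)$ such that $\mathcal LH_\nu=0$ on the closed unit ball, and such that the functions $h_\nu=(n+1)H_\nu/u^0$ are real analytic near $0$ and have linearly independent $k$-jets at $0$.*

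*Proof.* We separate variables as in [Fo75]. Let $Y$ be a harmonic polynomial of bidegree $(p,q)$. Then
$$\sum_a\partial_a\partial_{\bar a}\big(Y|z|^{2l+2}\big)=(l+1)(l+p+q+n)\,Y|z|^{2l}.$$
Hence $H=Y\sum_{l\ge0}c_l|z|^{2l}$ solves $\mathcal LH=0$ in the ball, provided that
$$c_0=1,\qquad c_{l+1}=\frac{(l+p-1)(l+q-1)}{(l+1)(l+p+q+n)}\,c_l.$$
The ratio is $1-(n+3)/l+O(l^{-2})$. So $c_l=O(l^{-n-3})$, and $H$ is of class $C^2$ on the closed ball.

Taking real and imaginary parts, we obtain $D$ real solutions whose lowest order terms form a basis of the real harmonic polynomials of degree at most $k$. Their $k$-jets are linearly independent, and they remain so after multiplication by $(n+1)/u^0$. Finally, extend these solutions to compactly supported $C^2$ functions. ∎

For $t\in\mathbb C^D$, set
$$u_t(z)=1-|z|^2-\sum_\nu(\mathrm{Re}\,t_\nu)\,H_\nu(z)-B|t|^2.$$
The real Hessian of $-u$ in a direction $(\zeta,\tau)$ is
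$$(2+O(|t|))|\zeta|^2+O(|\zeta|\,|\tau|)+2B|\tau|^2.$$
We can therefore fix $B$ so large that $u_t(z)$ is jointly concave in $(z,t)$ for small $|t|$.

**Proposition 4.3.** *For each small $\varepsilon>0$ there exist a proper algebraic subset $S\subset\mathbb C^D$, a smooth proper family $(X_t)_{t\notin S}$ of possibly disconnected $n$-dimensional manifolds with ample canonical bundle, and open embeddings*
$$\iota_t:\{|z|<3/4\}\to X_t\qquad(|t|<2\varepsilon,\ t\notin S),$$
*holomorphic in $(z,t)$, such that the potential $\varphi_t$ of $\iota_t^*\omega_{X_t}$ satisfies*
$$\sup_{|z|\le1/2,\ |t|<2\varepsilon,\ t\notin S}\Big|\varphi_t-\varphi^0-\sum_\nu(\mathrm{Re}\,t_\nu)\,h_\nu\Big|=o(\varepsilon)\quad\text{as }\varepsilon\to0.\tag{4.3}$$

*Proof.* Put $\delta=\varepsilon^2$ and $R=\varepsilon^{-2}$. The sets
$$\mathcal K=\{(z,t):|t|\le2\varepsilon,\ u_t(z)\ge\delta\},\qquad\Sigma=\{(z,t):|t|\le2\varepsilon,\ u_t(z)=-\delta\}$$
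are compact and disjoint, and $\mathcal K$ is convex. So there are complex affine functions $p_1,\dots,p_N$ of $(z,t)$, with $N>2n$, and a number $r<1$, such that
$$\max_i|p_i|<r\ \text{ on }\mathcal K,\qquad\max_i|p_i|>1\ \text{ on }\Sigma.\tag{4.4}$$

Choose $m$ satisfying (2.3), and take $Z=\mathbb P^n$ and $L=\mathcal O(1)$. Homogenizing $p_i(\cdot,t)$ and the constant $1$, we obtain a parameter $\lambda(t)\in\Lambda$ which is an affine function of $t$. Add a small constant vector to it, so that $\lambda(0)\in G_m$. The denominators still have no zeros on $\{|z|\le2\}$, and the quotients $P_i(z,t)$ still satisfy (4.4). The set $S=\{t:\lambda(t)\notin G_m\}$ is a proper algebraic subset. We put $X_t=X_{\lambda(t)}$.

Let $|t|<2\varepsilon$ and $t\notin S$. Put $K_t=\{u_t\ge\delta\}$ and $V_t=\{u_t>-\delta\}$. Let $\Pi_t$ be the component of $\{z\in V_t:\max_i|P_i(z,t)|<1\}$ containing the convex set $K_t$. By (4.4) we have $\Pi_t\Subset V_t$. So (2.2) defines $\iota_t$ and $\varphi_t$ on $\Pi_t$, which contains $\{|z|<3/4\}$ when $\varepsilon$ is small.

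The set $V_t$ lies within distance $O(\varepsilon)$ of the unit ball, and the continuous functions $\mathcal LH_\nu$ vanish on that ball. By (4.2), there is $\eta=o(\varepsilon)$, independent of $t$, such that
$$e^{-\eta}\le J(u_t+c)\le e^{\eta}\quad\text{on }V_t,\ \text{ for all constants }|c|\le2\delta.\tag{4.5}$$

We first bound $\varphi_t$ from above. The function $\varphi_t-\psi[u_t-\delta]$ tends to $-\infty$ at the boundary of $K_t$, so it has an interior maximum. At that point $(\varphi_t)_{a\bar b}\le\psi[u_t-\delta]_{a\bar b}$ as Hermitian matrices. Taking determinants and using (1.1), (4.1) and (4.5), we get
$$\varphi_t\le\psi[u_t-\delta]+\eta\quad\text{in the interior of }K_t.$$

For the lower bound, note that $\psi[u_t+2\delta]$ is convex on $V_t$, hence plurisubharmonic. By (4.1) and (4.5), the function $w=\psi[u_t+2\delta]-\varphi_t-\eta$ satisfies the hypotheses of Lemma 3.1 for the metric $\iota_t^*\omega_{X_t}$ on $\Pi_t$. By Lemma 2.3, the balls of radius $R$ centred in $K_t$ are relatively compact in $\Pi_t$. Hence
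$$\varphi_t\ge\psi[u_t+2\delta]-\eta-nA\varepsilon^2\quad\text{on }K_t.$$

On $\{|z|\le1/2\}$, both $\psi[u_t-\delta]$ and $\psi[u_t+2\delta]$ equal $\varphi^0+\sum(\mathrm{Re}\,t_\nu)h_\nu+O(\varepsilon^2)$. This proves (4.3). ∎

Estimate (4.3) does not by itself show that the jets of the $\varphi_t$ fill an open set, since we have no control of $S$ or of the derivatives in $t$. Plurisubharmonicity supplies the missing control.

*Proof of Theorem 1.4.* By Schumacher's theorem [Sc12], in a smooth proper family of manifolds with ample canonical bundle, the fibrewise Kähler–Einstein volume forms define a smooth metric with semipositive curvature on the relative canonical bundle. In the coordinates $(z,t)$ of Proposition 4.3, this says that $\varphi_t(z)$ is smooth and plurisubharmonic for $t\notin S$. Put
$$\Psi(z,t)=\varphi_t(z)-\varphi^0(z)-\sum_\nu(\mathrm{Re}\,t_\nu)\,h_\nu(z).$$
For each fixed $z$ with $|z|\le1/2$, this function is plurisubharmonic in $t$, and $|\Psi|\le\mu$ with $\mu=o(\varepsilon)$. Being bounded, it extends across $S$ to a subharmonic function on $\{|t|<2\varepsilon\}$.

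Let $\chi\ge0$ be a cut-off function supported in this ball, equal to $1$ for $|t|\le\varepsilon$, and with Euclidean Laplacian $|\Delta_t\chi|\le C\varepsilon^{-2}$. Here and below, constants do not depend on $\varepsilon$. Since $\Psi+\mu\ge0$, regularization gives $\Delta_t(\Psi+\mu)^2\ge2|\nabla_t\Psi|^2$. Therefore
$$\int_{|t|<\varepsilon}|\nabla_t\Psi|^2\le\frac12\int(\Psi+\mu)^2\,\Delta_t\chi\le C'\mu^2\varepsilon^{2D-2}.$$
The ball $\{|t|<\varepsilon\}$ has volume proportional to $\varepsilon^{2D}$. Integrating in $z$ and applying Fubini's theorem, we find $t_\varepsilon\notin S$ with $|t_\varepsilon|<\varepsilon$ and
$$\int_{|z|<1/2}|\nabla_t\Psi(z,t_\varepsilon)|^2\le C''\frac{\mu^2}{\varepsilon^2}\longrightarrow0.$$
In other words, the functions
$$h_{\nu,\varepsilon}=\frac{\partial\varphi_t}{\partial\,\mathrm{Re}\,t_\nu}\Big|_{t=t_\varepsilon}$$
converge to $h_\nu$ in $L^2(\{|z|<1/2\})$ as $\varepsilon\to0$.

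By (4.3) and Lemma 3.2, the metrics $\omega_\varepsilon=i\partial\bar\partial\varphi_{t_\varepsilon}$ converge to the metric of the ball, in the $C^\infty$ topology on compact subsets of $\{|z|<1/2\}$. Differentiating (1.1) in $t$ gives
$$\Delta_{\omega_\varepsilon}h_{\nu,\varepsilon}=h_{\nu,\varepsilon}.$$
Interior elliptic estimates now show that $h_{\nu,\varepsilon}\to h_\nu$ in $C^\infty$ near $0$. By Lemma 4.2, the $k$-jets of $h_{1,\varepsilon},\dots,h_{D,\varepsilon}$ are linearly independent for small $\varepsilon$.

Consider the map which sends $t$ to the $k$-jet of $\varphi_t$ at $0$. It takes values in $\mathcal E_k^{\rm c}$, and it has rank $D=\dim\mathcal E_k$ at $t_\varepsilon$. Hence the $k$-jet of $\varphi_{t_\varepsilon}$ is an interior point of $\mathcal E_k^{\rm c}$. These jets converge to the $k$-jet of $\varphi^0$ as $\varepsilon\to0$. ∎

**Problem 4.4.** Theorem 1.4 rules out additional analytic equations, but it does not rule out inequalities. For $n\ge2$, is $\mathcal E_k^{\rm c}$ dense in $\mathcal E_k$ for all $k$? It would also be interesting to determine which complete Kähler–Einstein manifolds that are not Stein are limits of compact ones.

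## References

[An06] Anderson, M.T. *Dehn filling and Einstein metrics in higher dimensions*, J. Differential Geom. **73** (2006), 219–261.

[Au78] Aubin, T. *Équations du type Monge-Ampère sur les variétés kählériennes compactes*, Bull. Sci. Math. **102** (1978), 63–95.

[Ba12] Bamler, R. *Construction of Einstein metrics by generalized Dehn filling*, J. Eur. Math. Soc. **14** (2012), 887–909.

[Br86] Brooks, R. *Circle packings and co-compact extensions of Kleinian groups*, Invent. Math. **86** (1986), 461–469.

[CY80] Cheng, S.-Y., Yau, S.-T. *On the existence of a complete Kähler metric on non-compact complex manifolds and the regularity of Fefferman's equation*, Comm. Pure Appl. Math. **33** (1980), 507–544.

[DLS94] Demailly, J.-P., Lempert, L., Shiffman, B. *Algebraic approximations of holomorphic maps from Stein domains to projective manifolds*, Duke Math. J. **76** (1994), 333–363.

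[Fe76] Fefferman, C. *Monge-Ampère equations, the Bergman kernel, and geometry of pseudoconvex domains*, Ann. of Math. **103** (1976), 395–416.

[FP20] Fine, J., Premoselli, B. *Examples of compact Einstein four-manifolds with negative curvature*, J. Amer. Math. Soc. **33** (2020), 991–1038.

[Fo75] Folland, G.B. *Spherical harmonic expansion of the Poisson-Szegő kernel for the ball*, Proc. Amer. Math. Soc. **47** (1975), 401–408.

[GH25] Guenancia, H., Hamenstädt, U. *Kähler-Einstein metrics of negative curvature*, arXiv:2503.02838.

[Ha57] Hano, J. *On Kaehlerian homogeneous spaces of unimodular Lie groups*, Amer. J. Math. **79** (1957), 885–900.

[Hi64] Hironaka, H. *Resolution of singularities of an algebraic variety over a field of characteristic zero*, Ann. of Math. **79** (1964), 109–326.

[Ko84] Kobayashi, R. *Kähler-Einstein metric on an open algebraic manifold*, Osaka J. Math. **21** (1984), 399–418.

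[MY83] Mok, N., Yau, S.-T. *Completeness of the Kähler-Einstein metric on bounded domains and the characterization of domains of holomorphy by curvature conditions*, Proc. Sympos. Pure Math. **39**, Part 1 (1983), 41–59.

[Sa07] Savin, O. *Small perturbation solutions for elliptic equations*, Comm. Partial Differential Equations **32** (2007), 557–578.

[Sc12] Schumacher, G. *Positivity of relative canonical bundles and applications*, Invent. Math. **190** (2012), 1–56.

[SSW20] Song, J., Sturm, J., Wang, X. *Riemannian geometry of Kähler-Einstein currents III: compactness of Kähler-Einstein manifolds of negative scalar curvature*, arXiv:2003.04709.

[St84] Stout, E.L. *Algebraic domains in Stein manifolds*, Contemp. Math. **32** (1984), 259–266.

[Ya78a] Yau, S.-T. *On the Ricci curvature of a compact Kähler manifold and the complex Monge-Ampère equation, I*, Comm. Pure Appl. Math. **31** (1978), 339–411.

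[Ya78b] Yau, S.-T. *A general Schwarz lemma for Kähler manifolds*, Amer. J. Math. **100** (1978), 197–203.
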